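\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}

\title{Stable rank and strict comparison for Hecke $C^*$-algebras of indefinite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the reduced Hecke $C^*$-algebra of an irreducible Coxeter system which is neither finite nor affine has stable rank one, for every positive parameter. More precisely, it has a simple ideal of finite codimension, and this ideal has a unique tracial state and strict comparison. We also determine the parameters for which the algebra is selfless. The method is to follow the Hecke operators through a family of nested cones.
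\end{abstract}

\section{Introduction}

\textit{Hecke algebras} are deformations of the group algebras of Coxeter groups. When the parameters are those of a regular building, the Hecke algebra is spanned by the transition operators of the isotropic random walks of bounded range. Its norm closure is the \textit{reduced Hecke $C^*$-algebra}, whose representations are the tempered representations of the Hecke algebra. For finite and affine Coxeter groups these $C^*$-algebras are of type~I and their theory is classical. This paper concerns the remaining irreducible Coxeter groups, which are said to be of \textit{indefinite type}.

Work on indefinite types has concentrated on right-angled groups. For these, Garncarek~\cite{Gar} and Raum and Skalski~\cite{RS} found the centre of the associated von Neumann algebra. Klisse~\cite{Kl}, extending results of Caspers, Klisse and Larsen~\cite{CKL}, decided when the $C^*$-algebra is simple. More is known for free products. Dykema~\cite{Dyk} described the ideals of reduced free products of finite dimensional abelian algebras and proved that these products have stable rank one. Klisse and Pagliero~\cite{KP} recently showed that the simple Hecke $C^*$-algebras of $(\mathbb Z/2\mathbb Z)^{*n}$, $n\geq3$, are (completely) selfless, and hence have strict comparison. We settle the problems of stable rank and selflessness for all indefinite types and all parameters.

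Some definitions are needed to state the result. Let $(W,S)$ be a Coxeter system with $S$ finite and length function $\ell$. Let $q=(q_s)_{s\in S}$ be positive numbers with $q_s=q_t$ whenever $s$ and $t$ are conjugate, and put $p_s=q_s^{1/2}-q_s^{-1/2}$. Define operators on $\ell^2(W)$ by
$$
T_s\delta_x=\begin{cases}\delta_{sx}&\text{if }\ell(sx)>\ell(x),\\ \delta_{sx}+p_s\delta_x&\text{if }\ell(sx)<\ell(x).\end{cases}
$$
They generate the Hecke algebra $\cH$. Its norm closure $A=C^*_q(W)$ carries the faithful tracial state $\tau(a)=\langle a\delta_e,\delta_e\rangle$. For a reduced expression $w=s_1\cdots s_n$ let $\hat q_w=\prod_i\min(q_{s_i},q_{s_i}^{-1})$, and set
$$
\varrho(q)=\limsup_{n\to\infty}\Bigl(\sum_{\ell(w)=n}\hat q_w\Bigr)^{1/n}.
$$

A unital $C^*$-algebra has \textit{stable rank one} if its invertible elements are dense. Extend $\tau$ to matrices by summing over the diagonal, and let $d_\tau(a)=\lim_k\tau(a^{1/k})$ for $a\geq0$. For positive $a,b$ write $a\precsim b$ if $a$ is a limit of elements $x^*bx$. An ideal $J$ of $A$ has \textit{strict comparison} with respect to $\tau$ if $d_\tau(a)<d_\tau(b)$ implies $a\precsim b$ for all $a,b\in M_n(J)_+$ and all~$n$. Ideals are always closed and two-sided. Following Robert~\cite{Rob}, $(A,\tau)$ is \textit{selfless} if the diagonal embedding of $A$ in a norm ultrapower $A^\cU$ extends to a state preserving embedding of a reduced free product $(A,\tau)*(B,\varphi)$ with $B\neq\mathbb C$.

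For group algebras these properties are usually proved by playing ping-pong with the canonical unitaries. The basis elements $T_w$ of $\cH$ are not unitary, and in general $W$ does not split as an amalgamated product. We work instead with cones, as do Gilch, M\"uller and Parkinson~\cite{GMP} in their study of entropy on Fuchsian buildings. They retract a random walk onto an apartment, note that deep inside a cone the retracted walk depends only on the type of the cone, and cut its trajectories along nested cones. Up to normalisation and inversion, the $T_w$ are the transition operators of such retracted walks. By following them along nested cones we find that their failure to be unitary is captured, on average, by a single positive element $G\in A$. The ideal generated by $G$ is the ideal $J$ in our main theorem.

\begin{thm}\label{thm:main}
Let $(W,S)$ be an irreducible Coxeter system of finite rank which is neither finite nor affine. Let $q$ be any positive parameter and let $A=C^*_q(W)$. Then:
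\begin{enumerate}
\item $A$ has a simple ideal $J$ such that $A/J$ is finite dimensional. The ideal $J$ has a unique tracial state, and has strict comparison with respect to $\tau$.
\item $A$ has stable rank one.
\item $(A,\tau)$ is selfless if and only if $\varrho(q)>1$. In this case $J=A$.
\end{enumerate}
\end{thm}

In particular $A$ has finitely many ideals and finitely many extreme tracial states. If all $q_s$ equal $q$ then $\varrho(q)$ is $\min(q,q^{-1})$ times the exponential growth rate of $W$. For example, the reflection group of a hyperbolic pentagon with all angles $\pi/3$ gives a selfless algebra exactly when $2-\sqrt3<q<2+\sqrt3$. The ideal $J$ need not be a direct summand, as one sees already for free products with $\varrho(q)=1$. So $A/J$ may have representations which do not occur in $\ell^2(W)$ and are invisible to the von Neumann algebra. Most of Section~\ref{sec:quotient} is devoted to them.

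Several other ideas in the proof are borrowed. The averaging in Section~\ref{sec:ideal} descends from Powers~\cite{Pow}. Writing a long element as a creation plus an annihilation operator, and deducing selflessness from this, is the method of Ozawa~\cite{Oz}, whose results cover the case $q=1$; see also~\cite{AGKP}. Projections onto cones were used for Hecke $C^*$-algebras in~\cite{Kl}. Section~\ref{sec:quotient} adapts Sullivan's shadow argument~\cite{Sul} and the construction of harmonic cocycles due to Mok, Korevaar and Schoen, and Shalom (see~\cite{Sha}).

Section~\ref{sec:coxeter} contains the geometry of cones that we need. In Section~\ref{sec:ideal} we construct $J$ and prove strict comparison, and in Section~\ref{sec:quotient} we show that $A/J$ is finite dimensional. The proof of Theorem~\ref{thm:main} is completed in Section~\ref{sec:main}. One result on walls is proved in the appendix.

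\section{Coxeter groups and Hecke algebras}\label{sec:coxeter}

From now on $(W,S)$ and $q$ are as in Theorem~\ref{thm:main}. General references for this section are \cite{AB,Dav}. We use the fact, proved in~\cite{Qi}, that every $h\neq e$ has an infinite conjugacy class in $W$. The letter $c$ denotes a constant which may change from line to line.

\subsection{Walls and cones}

Let $d(x,y)=\ell(x^{-1}y)$, and let $\cB_n$ and $W_n$ be the ball and the sphere of radius $n$ about $e$. We write $u\cdot v$ to indicate that the product is \textit{reduced}, that is, $\ell(uv)=\ell(u)+\ell(v)$, and similarly for more factors.

The \textit{half-spaces} of $W$ are the left translates of the sets $\alpha_s=\{x\mid \ell(sx)<\ell(x)\}$. A half-space $\alpha$ is exchanged with its complement $\alpha^c$ by a reflection $r_\alpha$, and $\{\alpha,\alpha^c\}$ is a \textit{wall}. A wall \textit{cuts} a set if both of its sides meet the set. A path is a geodesic if and only if it crosses no wall twice, so $d(x,y)$ is the number of walls separating $x$ from $y$. If $x,y\notin\alpha$ then $d(x,r_\alpha y)>d(x,y)$.

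Let $N(w)$ be the set of half-spaces containing $w$ but not $e$. The product $uv$ is reduced if and only if $u^{-1}$ lies in no member of $N(v)$. The \textit{cone} with root $u$ is
$$
C(u)=\{x\in W\mid \ell(x)=\ell(u)+d(u,x)\}=\bigcap_{\beta\in N(u)}\beta .
$$
The following result plays a role similar to that of the planarity used in~\cite{GMP}.

\begin{thm}\label{thm:chain}
There are half-spaces $D_k\supsetneq D_{k+1}$, $k\in\mathbb Z$, and an element $\sigma\in W$ such that $\sigma D_k=D_{k+2}$, no wall cuts both $D_k^c$ and $D_{k+1}$, and $D_{-1}\setminus D_2$ contains a half-space.
\end{thm}
\begin{proof}
See Appendix~\ref{app}.
\end{proof}

\begin{lemma}\label{lem:nested}
Suppose that a geodesic enters the half-spaces $\beta_1,\dots,\beta_n$ in this order, and that $\beta_i=gD_k$ and $\beta_j=gD_{k+1}$ for some $g\in W$. Then $\beta_l\supseteq gD_{k+1}$ for $l\leq i$, and $\beta_l\subseteq gD_k$ for $l\geq j$.
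\end{lemma}
\begin{proof}
For $l<i$ the wall of $\beta_l$ cuts $gD_k^c$, so it does not cut $gD_{k+1}$. The last vertex of the geodesic lies in both $\beta_l$ and $gD_{k+1}$, which gives the first claim. The second is symmetric.
\end{proof}

\subsection{Hecke operators and folding}

For a reduced expression $w=s_1\cdots s_n$ put $T_w=T_{s_1}\cdots T_{s_n}$. These operators are invertible and form a basis of $\cH$, with $T_w\delta_e=\delta_w$ and $T_w^*=T_{w^{-1}}$. The eigenvalues of $T_s$ are $q_s^{1/2}$ and $-q_s^{-1/2}$, so $T_wT_w^*\geq\hat q_w$.

Let $\lambda$ be the left regular representation of $W$, and let $P_E$ be the projection onto $\ell^2(E)$. If $ux$ is reduced for all $x\in E$ then $T_uP_E=\lambda_uP_E$, and so $T_uP_ET_u^*=P_{uE}$. In particular
\begin{equation}\label{eq:upper}
P_{C(u)}\leq T_uT_u^* .
\end{equation}
We have $T_s=(1+p_sP_{\alpha_s}\lambda_s)\lambda_s$. With $\beta_i=s_1\cdots s_{i-1}\alpha_{s_i}$ and $r_i=r_{\beta_i}$ this gives
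\begin{equation}\label{eq:fold}
T_w=(1+p_{s_1}P_{\beta_1}\lambda_{r_1})\cdots(1+p_{s_n}P_{\beta_n}\lambda_{r_n})\,\lambda_w .
\end{equation}
Call $y_n,y_{n-1},\dots,y_0$ a \textit{folding sequence} if for each $i$ either $y_{i-1}=y_i$, or $y_i\notin\beta_i$ and $y_{i-1}=r_iy_i$. In the second case there is a \textit{fold} at $i$. By~\eqref{eq:fold}, $T_w\delta_x$ is supported on the ends $y_0$ of the folding sequences with $y_n=wx$. In a building, such a sequence records how the retraction of a chamber changes as the centre of the retraction moves from $w$ to $e$.

Let $\cE$ be the Boolean algebra generated by the half-spaces. Expanding~\eqref{eq:fold} gives
\begin{equation}\label{eq:triangular}
T_w-\lambda_w\in\operatorname{span}\{P_E\lambda_g\mid E\in\cE,\ \ell(g)<\ell(w)\}.
\end{equation}

\subsection{An element which stops folding}

Let $L_0=\max_k d(D_k^c,D_{k+4})$, which is finite by periodicity, and let $K=2L_0+2$. Take a geodesic from a point of $D_{-1}^c$ to a point of $D_{K+2}$. After translating it together with the $D_k$, we may assume that its last vertex outside $D_0$ is $e$. Let $m$ be its first vertex in $D_{K+1}$. Then $D_0,\dots,D_{K+1}\in N(m)$, and by Lemma~\ref{lem:nested}
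\begin{equation}\label{eq:m}
D_{K+2}\subseteq\beta\subseteq D_{-1}\quad\text{for all }\beta\in N(m).
\end{equation}

\begin{prop}\label{prop:gate}
Suppose that $um$ and $mv$ are reduced, and let $w=umv$. Then:
\begin{enumerate}
\item $w=u\cdot m\cdot v$.
\item No wall cuts both $W\setminus C(u)$ and $C(um)$.
\item If $y\notin C(u)$ then $um$ lies on a geodesic from $w$ to $y$.
\item $(1-P_{C(u)})\,T_w\,(1-P_{C(v^{-1})})=0$.
\end{enumerate}
\end{prop}
\begin{proof}
Join $u^{-1},e,m,mv$ by geodesics. A wall crossed twice must be crossed by the first and third pieces. These pieces lie in $D_0^c$ and $D_1$ respectively, so there is no such wall. This proves~1.

Take a geodesic $e=w_0,w_1,\dots,w_n=w$ through $u$ and $um$. Let it enter $\beta_i$ at step $i$, and define $t_0<\dots<t_{K+1}$ by $\beta_{t_k}=uD_k$. Thus $\ell(u)<t_0$ and $t_{K+1}\leq\ell(um)$. By Lemma~\ref{lem:nested} we have $uD_1\subseteq C(u)$. Since $C(um)\subseteq uD_2$, part~2 follows.

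For $y=wx$ the following are equivalent: $um$ lies on a geodesic from $w$ to $y$; $x\in C(v^{-1})$; $y\notin\beta_j$ for all $j>\ell(um)$. So 3 and 4 follow if we show that every folding sequence with $y_n\in\beta_j$ for some $j>\ell(um)$ has $y_0\in C(u)$. (For 3, use the sequence without folds.)

For every $i\leq\ell(um)$ there is $j>i$ with $y_i\in\beta_j$. Indeed, either $y_i=y_n$, or we may take the smallest $j>i$ at which there is a fold. By Lemma~\ref{lem:nested}, for $2\leq k\leq K$,
\begin{equation}\label{eq:trap}
y_{t_k}\in uD_{k-1}\subseteq\beta_i\quad\text{for all }i\leq t_{k-2}.
\end{equation}
Put $t=t_K$, and let $f$ be the number of folds at indices $\leq t$. If $t_{K-2}<i\leq t$ then $uD_{K+1}\subseteq\beta_i\subseteq uD_{K-3}$, so $t-t_{K-2}\leq L_0$. By~\eqref{eq:trap} at most $L_0$ walls separate $w_t$ from both $e$ and $y_t$. Hence $\ell(y_t)\geq t+d(w_t,y_t)-2L_0$.

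At a fold we have $\ell(y_{i-1})>\ell(y_i)$ and $d(w_{i-1},y_{i-1})=d(w_i,y_i)$. At any other step this distance grows by at most one. Therefore
$$
t+d(w_t,y_t)-2L_0+f\leq\ell(y_0)\leq d(w_t,y_t)+t-f,
$$
and so $f\leq L_0$. Thus one of the $L_0+1$ intervals $(t_{k-2},t_k]$, $k=2,4,\dots,K$, contains no fold. For this $k$ we have $y_{t_{k-2}}=y_{t_k}$, and by~\eqref{eq:trap} no further fold is possible. Hence $y_0\in\beta_i$ for all $i\leq\ell(u)$, as required.
\end{proof}

\subsection{Nested cones and shadows}

Write $C=C(m)$ and $P=P_C$. If $xm$ is reduced then, by Proposition~\ref{prop:gate}.1, $xy$ is reduced for all $y\in C$, and $xC=C(xm)$. It follows that
$$
\Gamma=\{\gamma\in C\mid \gamma m\text{ is reduced}\}
$$
is a semigroup in which all products are reduced. For $\gamma,v\in\Gamma$ we have $\gamma C\subseteq C(\gamma)\subseteq C$, $C(\gamma v)=\gamma C(v)$ and $T_\gamma P=\lambda_\gamma P$.

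\begin{lemma}\label{lem:close}
If $xm$ and $x'm$ are reduced and $gxC\cap x'C\neq\emptyset$, then
$$
d(x',gx)\leq\ell(g)+2\ell(m)+|\ell(x)-\ell(x')|.
$$
\end{lemma}
\begin{proof}
If $gx\in C(x')$ then $d(x',gx)=\ell(gx)-\ell(x')$ and we are done. Otherwise take $z\in xC$ with $gz=x'\cdot m\cdot v$. By Proposition~\ref{prop:gate}.3,
$$
d(x'm,gx)=d(gz,gx)-\ell(v)=\ell(z)-\ell(x)-\ell(gz)+\ell(x')+\ell(m),
$$
and the claim follows.
\end{proof}

\begin{lemma}\label{lem:free}
\begin{enumerate}
\item The cone $C$ contains an involution $r$. There is a finite set $X\subset W$ such that $W=X\Gamma X$, and such that for every $w\in W$ there is $b\in X$ with $(wb)m$ reduced.
\item For every finite $F\subset W\setminus\{e\}$ there is $v\in\Gamma$ with $hC(v)\cap C(v)=\emptyset$ for all $h\in F$.
\end{enumerate}
\end{lemma}
\begin{proof}
Translate a half-space contained in $D_{-1}\setminus D_2$ by even powers of $\sigma$. This gives disjoint half-spaces $E_1,E_2,E_3\subseteq D_{K+2}$ and disjoint half-spaces $E_1',E_2',E_3'\subseteq D_{-1}^c$. Let $a_i$ and $b_j$ be their reflections, and let $X$ consist of these six elements. By~\eqref{eq:m} we have $E_i\subseteq C$, and $xm$ is reduced whenever $x^{-1}\in E_j'$. We may take $r=a_1$.

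Let $w\in W$. If $w^{-1}\notin E_j'$ then $(wb_j)m$ is reduced. Moreover $a_iwb_j\in\Gamma$ unless $wb_j\in E_i$ or $w^{-1}a_i\in E_j'$. Each of these two conditions excludes at most three of the nine pairs $(i,j)$. This proves~1.

Let $h\neq e$, and suppose that $hvC\cap vC\neq\emptyset$ for all $v\in\Gamma$. By Lemma~\ref{lem:close} the elements $v^{-1}hv$ have bounded length, so $\Gamma$ lies in finitely many cosets of the centraliser $Z$ of $h$. By~1, $W$ is a finite union of cosets of conjugates of $Z$. By B.~H.~Neumann's covering lemma $Z$ has finite index, a contradiction. So $hvC\cap vC=\emptyset$ for some $v\in\Gamma$, and $v^2$ works for $F=\{h\}$. Finally, if $v$ works for $F$ and $v'$ works for $\{v^{-1}hv\}$, then $vv'$ works for $F\cup\{h\}$.
\end{proof}

Fix $\gamma_0\in\Gamma$. Choose $v\in\Gamma$ with $\gamma_0C(v)\cap C(v)=\emptyset$, and let $\Sigma=\{v\gamma_0v,\ \gamma_0vv\}$. These two elements have equal length and disjoint cones. So the set $\Sigma^n$ of $n$-fold products consists of $2^n$ elements of equal length, and the cones $uC$, $u\in\Sigma^n$, are disjoint subsets of $C$.

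For each $w\in W$ choose $b\in X$ with $(wb)m$ reduced. Put $x_w=wb\gamma_0^2$, and call $O(w)=x_wC$ the \textit{shadow} of $w$. The product $x_wm$ is reduced, and $d(w,x_w)\leq c_0:=2\ell(\gamma_0)+\max_{b\in X}\ell(b)$. The \textit{multiplicity} of a family of sets is the supremum of the number of members containing a given point.

\begin{lemma}\label{lem:shadow}
\begin{enumerate}
\item The multiplicity of $(O(w))_{w\in W_n}$ is at most a constant $M$ independent of $n$, and these sets do not meet $\cB_{n-c_0}$.
\item Given finitely many walls, call $w$ \emph{bad} if one of them cuts $C(w)\cup O(w)$. The family of shadows of all bad elements has finite multiplicity.
\end{enumerate}
\end{lemma}
\begin{proof}
Part 1 follows from Lemma~\ref{lem:close} with $g=e$. For part 2 choose $R$ so that the given walls all cut $\cB_R$. Suppose that $z\in O(w)\cap O(w')$, where $\ell(w)>R+c_0$ and $\ell(w')>\ell(w)+3c_0$. In view of part~1 it suffices to show that $w'$ is not bad.

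Write $x_w=wb\gamma_0^2$ and $u=wb\gamma_0$. Then $z\in C(um)$ and $\ell(um)\leq\ell(w)+c_0$. For $y\in C(w')\cup O(w')$, travelling from $z$ to $y$ by way of $x_{w'}$ gives
$$
d(z,y)\leq\ell(z)+\ell(y)-2\ell(w')+3c_0<\ell(z)+\ell(y)-2\ell(um).
$$
So $um$ is not on a geodesic from $z$ to $y$, and Proposition~\ref{prop:gate}.3 gives $y\in C(u)\subseteq C(wbm)$. Since $\cB_R$ does not meet $C(wb)$, Proposition~\ref{prop:gate}.2 shows that $w'$ is not bad.
\end{proof}

\section{The simple ideal}\label{sec:ideal}

We define the element $G$ in Subsection~\ref{sub:G}. In Subsection~\ref{sub:creation} we construct creation operators with covariance $a\mapsto\tau(aG)G$, and in Subsection~\ref{sub:comparison} we apply them to the ideal generated by $G$.

\subsection{Convergence along nested cones}\label{sub:G}

Put $\Theta_w=\lambda_wT_w^*$, so that $\Theta_w^*\Theta_w=T_wT_w^*$. Prolonging a word changes this operator only on a deep cone.

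\begin{lemma}\label{lem:prolong}
Let $u\in\Gamma\cup\{e\}$, let $v=\gamma_1\gamma_2\gamma_3$ with $\gamma_i\in\Gamma$, and suppose that $vy$ is reduced. Then
$$
\|(\Theta_{uvy}-\Theta_{uv})\xi\|\leq2\|T_v\|\,\|T_y\|\,\|P_{uC}\xi\|\quad\text{for all }\xi\in\ell^2(W).
$$
In particular, $\|T_u\|\leq cn$ for all $u\in\Sigma^n$ and $n\geq1$.
\end{lemma}
\begin{proof}
Apply the adjoint of Proposition~\ref{prop:gate}.4 to $v$, using the copy of $m$ with which $\gamma_2$ begins. As $C(\gamma_1)\subseteq C$, the range of $T_v^*(1-P)$ lies in $\ell^2(C(\gamma_3^{-1}))$. Let $z\in C(\gamma_3^{-1})$. Then $z^{-1}$ ends with $\gamma_3$, which begins with $m$, and $\gamma_3y$ is reduced. So $z^{-1}y$ is reduced by Proposition~\ref{prop:gate}.1, and $T_y^*\delta_z=\lambda_y^*\delta_z$.

Hence $Y=(T_y^*-\lambda_y^*)T_v^*$ satisfies $Y=YP$. Since $PT_u^*=P\lambda_u^*=\lambda_u^*P_{uC}$,
$$
\Theta_{uvy}-\Theta_{uv}=\lambda_{uvy}YT_u^*=\lambda_{uvy}Y\lambda_u^*P_{uC}.
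$$
As $\|T_y\|\geq1$, the inequality follows. For the last claim, add one element of $\Sigma$ at a time.
\end{proof}

\begin{prop}\label{prop:G}
The elements $G_n=2^{-n}\sum_{u\in\Sigma^n}T_uT_u^*$ converge in norm to some $G\in A_+$ with $\tau(G)=1$. There is a constant $c_1$ such that
\begin{equation}\label{eq:lower}
T_wT_w^*\leq c_1\bigl(P_{O(w)}+T_{x_w}GT_{x_w}^*\bigr)\quad\text{for all }w\in W.
\end{equation}
\end{prop}
\begin{proof}
Let $u_n$ be the random walk from $e$ with independent increments uniform on $\Sigma$, defined on a probability space $\Omega$. Define $\mathbf\Theta_n:\ell^2(W)\to L^2(\Omega;\ell^2(W))$ by $\mathbf\Theta_n\xi=\Theta_{u_n}\xi$. Then $\mathbf\Theta_n^*\mathbf\Theta_n=G_n$. For $n\geq3$, Lemma~\ref{lem:prolong} and the disjointness of the cones give
$$
\|(\mathbf\Theta_{n+1}-\mathbf\Theta_n)\xi\|^2\leq c\,\mathbb E\|P_{u_{n-3}C}\xi\|^2\leq c\,2^{-n}\|P\xi\|^2 .
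$$
So $\mathbf\Theta_n$ and $G_n$ converge in norm, and $\|G_3^{1/2}\xi\|\leq\|G^{1/2}\xi\|+c\|P\xi\|$. Also $\tau(G_n)=1$ for all $n$.

Since $G_3$ is invertible we get $1\leq c(P+G)$. Conjugating by $T_{x_w}$ bounds $T_{x_w}T_{x_w}^*$ by a multiple of the right side of~\eqref{eq:lower}. Finally $T_w=T_{x_w}a$, where $a$ is a product of at most $c_0$ operators $T_s^{\pm1}$, so $T_wT_w^*\leq cT_{x_w}T_{x_w}^*$.
\end{proof}

\subsection{Creation operators}\label{sub:creation}

Fix a free ultrafilter $\cU$ on $\mathbb N$, and let $\mathbb B\supseteq A^\cU\supseteq A$ be the norm ultrapower of $B(\ell^2(W))$.

\begin{prop}\label{prop:creation}
\begin{enumerate}
\item There are finite sets $F_R=F_R^{-1}\subset W$, $R\in\mathbb N$, such that for all $a\in A$
$$
\frac1{|F_R|}\sum_{w\in F_R}T_w^*aT_w\ \xrightarrow{R\to\infty}\ \tau(aG)G\quad\text{in norm}.
$$
\item For every $n$ there are $L_{\mu\nu}\in\mathbb B$, $1\leq\mu,\nu\leq n$, such that $L_{\mu\nu}+L_{\nu\mu}^*\in A^\cU$ and
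$$
L_{\mu\nu}^*\,a\,L_{\mu'\nu'}=\delta_{\mu\mu'}\delta_{\nu\nu'}\,\tau(aG)G\quad\text{for all }a\in A.
$$
\end{enumerate}
\end{prop}
\begin{proof}
Fix $n$ and $R$; constants may depend on both. Let $\cH_R$ be the span of the $T_g$ with $g\in\cB_R$, and put $R'=R+2\ell(m)$. Take $v$ from Lemma~\ref{lem:free}.2 for $F=\cB_{R'}\setminus\{e\}$. Let $k$ be large and $N=2^k$. Let $I$ be the disjoint union of $n$ copies $I_1,\dots,I_n$ of $\Sigma^k$, and write $z_i\in\Sigma^k$ for the element underlying $i\in I$.

\emph{Choice of cones.} For $(i,j)\in I^2$ choose successively $b_{ij}\in z_i\Sigma^{3k}$ such that $d(b_{i'j'},gb_{ij})>R'$ whenever $g\in\cB_R$ and $(i,j)\neq(i',j')$. This is possible for large $k$, because at each stage at most $n^2N^2|\cB_R||\cB_{R'}|$ of the $N^3$ candidates are excluded. Put $u_{ij}=b_{ij}v$ and $P_{ij}=P_{C(u_{ij})}$.

Suppose that $g\in\cB_R$ and that $gC(u_{ij})$ meets $C(u_{i'j'})$. By Lemma~\ref{lem:close} we have $(i,j)=(i',j')$ and $h=b_{ij}^{-1}gb_{ij}\in\cB_{R'}$. As $hC(v)$ meets $C(v)$, we get $g=e$.

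Let $a\in\cH_R$. By~\eqref{eq:triangular}, $a\delta_x$ is supported in $\cB_Rx$, and $\langle a\delta_x,\delta_x\rangle$ is determined by the position of $x$ relative to a finite set of walls depending only on $R$. For large $k$, Proposition~\ref{prop:gate}.2 applied to the last factor of $z_i$ shows that none of these walls cuts $C(z_i)$. Therefore
\begin{equation}\label{eq:compress}
P_{i'j'}\,a\,P_{ij}=\delta_{ii'}\delta_{jj'}\,a_i\,P_{ij},\qquad\text{where } a_i=\langle a\delta_{z_i},\delta_{z_i}\rangle=\tau(aT_{z_i}T_{z_i}^*).
\end{equation}

\emph{Splitting.} Let $r\in C$ be an involution and put $w_{ij}=u_{ij}ru_{ji}^{-1}$. This product is reduced: $u_{ji}r$ is reduced, so its inverse $r\cdot u_{ji}^{-1}$ lies in $C$. The $w_{ij}$ are distinct, and $T_{ij}:=T_{w_{ij}}$ satisfies $T_{ij}^*=T_{ji}$. Since $r$ begins with $m$, Proposition~\ref{prop:gate}.4 gives $(1-P_{ij})T_{ij}(1-P_{ji})=0$. Hence
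$$
T_{ij}=Y_{ij}+Y_{ji}^*,\qquad\text{where }Y_{ij}=P_{ij}T_{ij}\bigl(1-\tfrac12P_{ji}\bigr).
$$
Define $L^{(k)}_{\mu\nu}=N^{-1}\sum_{i\in I_\mu,\,j\in I_\nu}Y_{ij}$. Then $L^{(k)}_{\mu\nu}+L^{(k)*}_{\nu\mu}\in\cH$. By~\eqref{eq:compress}, for $a\in\cH_R$,
\begin{equation}\label{eq:LaL}
L^{(k)*}_{\mu\nu}aL^{(k)}_{\mu'\nu'}=\frac{\delta_{\mu\mu'}\delta_{\nu\nu'}}{N^2}\sum_{i\in I_\mu,\,j\in I_\nu}Y_{ij}^*aY_{ij},\qquad Y_{ij}^*aY_{ij}=a_iY_{ij}^*Y_{ij}.
\end{equation}

\emph{Estimates.} Let $z_j'\in\Sigma^{k-3}$ be obtained from $z_j$ by deleting its last three factors, so that $P_{ji}\leq P_{z_j'C}$. Write $w_{ji}=z_j\cdot y$. By Lemma~\ref{lem:prolong}, both $\|T_{ij}\|$ and $\|T_y\|$ are at most $ck^2$. We have $T_{ij}=\lambda_{w_{ij}}\Theta_{w_{ji}}$ and $\|Y_{ji}^*\xi\|\leq\|T_{ij}\|\|P_{ji}\xi\|$. Lemma~\ref{lem:prolong} now gives
$$
\|(T_{ij}-Y_{ij})\xi\|+\|(Y_{ij}-\lambda_{w_{ij}}\Theta_{z_j})\xi\|\leq ck^2\|P_{z_j'C}\xi\| .
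$$
The mean square of the right side over $j\in I_\nu$ is at most $ck^42^{-k}\|\xi\|^2$. The mean of $\Theta_{z_j}^*\Theta_{z_j}$ is $G_k$. Thus $N^{-1}\sum_{j\in I_\nu}Y_{ij}^*Y_{ij}\to G$ in norm as $k\to\infty$, uniformly in $i$. Also $N^{-1}\sum_{i\in I_\mu}a_i=\tau(aG_k)$.

So~\eqref{eq:LaL} tends to $\delta_{\mu\mu'}\delta_{\nu\nu'}\tau(aG)G$, uniformly on the unit ball of $\cH_R$. By the same estimate the limit is unchanged if $Y_{ij}^*aY_{ij}$ is replaced by $T_{ij}^*aT_{ij}$. For each $R$ choose $k$ so that all these errors are below $1/R$. The resulting sequences $(L^{(k)}_{\mu\nu})_R$ are bounded, as one sees by taking $a=1$, and they define $L_{\mu\nu}$. For part~1 take $n=1$ and $F_R=\{w_{ij}\}$. Both statements extend from $\cH$ to $A$ by density.
\end{proof}

\subsection{Strict comparison}\label{sub:comparison}

Let $J$ be the ideal of $A$ generated by $G$.

\begin{prop}\label{prop:simple}
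The ideal $J$ is simple, and its only tracial state is a multiple of $\tau|_J$.
\end{prop}
\begin{proof}
Let $I\subseteq J$ be a nonzero ideal. Since $IJ\neq0$, there is $a\in I_+$ with $aG\neq0$. Then $\tau(aG)>0$, so $G\in I$ by Proposition~\ref{prop:creation}.1.

A tracial state of $J$ extends to a tracial state $f$ of $A$. As $F_R$ is symmetric, the mean of $T_wT_w^*$ over $F_R$ tends to $G$. Applying $f$ to Proposition~\ref{prop:creation}.1 therefore gives $f(aG)=\tau(aG)f(G)$ for all $a\in A$. Hence $f=f(G)\tau$ on $AGA$, and so on $J$.
\end{proof}

Call $g\in M_n(J)_+$ \textit{admissible} if it is a finite sum $\sum_\mu x_\mu Gx_\mu^*$ with columns $x_\mu\in M_{n,1}(A)$. Since $G\otimes e_{11}$ generates $M_n(J)$ as an ideal, $(a-\eps)_+$ is admissible for all $a\in M_n(J)_+$ and $\eps>0$, by a standard property of ideals~\cite[Section~2]{KR}. Hence so is $f(a)$, for every continuous $f\geq0$ vanishing near $0$.

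\begin{lemma}\label{lem:circular}
For admissible $g,h\in M_n(J)_+$ there are $L,L'\in M_n(\mathbb B)$ with $L+L'^*\in M_n(A^\cU)$ and
$$
L^*aL=\tau(ag)h,\qquad L'^*aL'=\tau(ah)g\qquad\text{for all }a\in M_n(A).
$$
If $g=h$ we may take $L=L'$.
\end{lemma}
\begin{proof}
Write $g=\sum x_\mu Gx_\mu^*$ and $h=\sum y_\nu Gy_\nu^*$ with the same number of terms. Put $L=\sum x_\mu L_{\mu\nu}y_\nu^*$ and $L'=\sum y_\nu L_{\nu\mu}x_\mu^*$, and apply Proposition~\ref{prop:creation}.2.
\end{proof}

\begin{thm}\label{thm:comparison}
The ideal $J$ has strict comparison with respect to $\tau$.
\end{thm}
\begin{proof}
Let $a,b\in M_n(J)_+$ with $d_\tau(a)<d_\tau(b)$, and let $a_0=(a-\eps)_+$. By functional calculus choose admissible contractions $h\in C^*(a)$ and $g,g'\in C^*(b)$ with
$$
ha_0=a_0,\qquad g'g=g,\qquad \tau(g)>d_\tau(a)\geq\tau(h).
$$
Take $L,L'$ for $g,h$ from Lemma~\ref{lem:circular}, and put $x=(L+L'^*)a_0^{1/2}$. We have $L^*g'^2L=\tau(g)h$ and $\|L'\|^2\leq\tau(h)$. So in any representation of $M_n(\mathbb B)$,
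$$
\|g'x\xi\|\geq\bigl(\tau(g)^{1/2}-\tau(h)^{1/2}\bigr)\|a_0^{1/2}\xi\| .
$$
Thus $a_0\leq c\,x^*g'^2x$, and so $a_0\precsim b$ in $M_n(A^\cU)$. Passing to representing sequences gives $a_0\precsim b$ in $M_n(A)$, and hence in the ideal $M_n(J)$. As $\eps>0$ was arbitrary, $a\precsim b$.
\end{proof}

\section{The quotient by the simple ideal}\label{sec:quotient}

Let $Q=A/J$, with quotient norm $\|\cdot\|_Q$. In this section we prove that $Q$ is finite dimensional (Theorem~\ref{thm:finite}). We first bound sums over spheres in $Q$. We then prove a uniqueness statement for functionals supported at infinity, and use it to show that $Q$ has no harmonic derivations.

\subsection{Sums over spheres}

Let $\Phi_n=\sum_{w\in W_n}T_wT_w^*=\sum_{w\in W_n}T_w^*T_w$, and put $c_2=\max(c_1M,2)$. By \eqref{eq:upper}, \eqref{eq:lower} and Lemma~\ref{lem:shadow}.1 there are $j_n\in J$ with
\begin{equation}\label{eq:sphere}
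1-P_{\cB_{n-1}}\leq\Phi_n\leq c_2(1-P_{\cB_{n-c_0}})+j_n .
\end{equation}
In particular $\|\Phi_n\|_Q\leq c_2$. Moreover $\Phi_{n+k}\leq\sum_{u\in W_n}T_u\Phi_kT_u^*$, so the norms of the $\Phi_n$ are submultiplicative in every representation.

\begin{lemma}\label{lem:dichotomy}
Let $\pi$ be a representation of $Q$. There are central projections $z_k\in\pi(Q)''$ such that $\|z_k\pi(\Phi_n)\|$ decays exponentially in $n$ for each $k$, and $\pi(\Phi_n)\geq1-\bigvee_kz_k$ for all $n$.
\end{lemma}
\begin{proof}
Regard $\pi$ as a representation of $A$. A central projection splits it into a part disjoint from $\ell^2(W)$ and a part contained in a multiple of $\ell^2(W)$.

Extend a vector state of the first part to a state of $B(\ell^2(W))$. By disjointness its normal part is zero, so it vanishes on the compact operators. Hence $\Phi_n\geq1$ in the first part, by~\eqref{eq:sphere}.

For the second part it suffices to treat $z\ell^2(W)$, where $z$ is the projection onto the vectors annihilated by $J$. This projection is central in $A''$. Let $\mathcal J$ be the modular conjugation, $(\mathcal J\xi)(w)=\overline{\xi(w^{-1})}$. It commutes with $z$ and with $P_{\cB_k}$, and $\mathcal JA''\mathcal J=A'$. By~\eqref{eq:sphere},
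$$
z\Phi_{k+c_0}\leq c_2\,z(1-P_{\cB_k})z\leq c_2\,z\mathcal J\Phi_k\mathcal J .
$$
In $zA''$, let $e_k$ be the spectral projection of $z\Phi_{k+c_0}$ for $(\frac12,\infty)$, and let $f_k$ be that of $z\Phi_k$ for $[0,\frac1{2c_2}]$. By the inequality, the commuting projections $e_k$ and $\mathcal Jf_k\mathcal J$ have product zero. This means that $e_kA''f_k=0$. So the central support $z_k$ of $f_k$ satisfies $\|z_k\Phi_{k+c_0}\|\leq\frac12$, and submultiplicativity gives exponential decay. The inequality also shows that $\tau(z\Phi_k)\to0$. Hence $\tau(z-f_k)\to0$ and $\bigvee_kz_k=z$.
\end{proof}

\subsection{Functionals at infinity}

The span of the $P_E\lambda_g$, with $E\in\cE$ and $g\in W$, is a $*$-algebra. Let $\mathfrak A\supseteq A$ be its closure. Let $\cP$ be the set of positive functionals on $\mathfrak A$ which vanish on $J$ and on $P_F$ for every finite $F\subset W$.

\begin{prop}\label{prop:unique}
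A linear combination of elements of $\cP$ which vanishes on $A$ is zero.
\end{prop}
\begin{proof}
Taking real and imaginary parts, we must show that if $\omega,\omega'\in\cP$ agree on $A$ then $\omega=\omega'$.

Let $E\in\cE$, and define bad elements using finitely many walls which determine $E$. The cones $C(w)$, $w\in W_n$, cover all but a finite set, so by~\eqref{eq:upper}
$$
\omega(P_E)\leq\sum_{w\in W_n,\ C(w)\cap E\neq\emptyset}\omega(T_wT_w^*).
$$
By~\eqref{eq:lower} we have $\omega(T_wT_w^*)=\omega'(T_wT_w^*)\leq c_1\omega'(P_{O(w)})$. If $w$ occurs in the sum and is not bad then $O(w)\subseteq E$, so these terms contribute at most $c_2\omega'(P_E)$. By Lemma~\ref{lem:shadow}.2 the sum of $\omega'(P_{O(w)})$ over all bad $w\in W$ is finite, so the contribution of the bad terms tends to $0$ as $n\to\infty$. Hence $\omega(P_E)\leq c_2\omega'(P_E)$.

The same applies to $\omega(a^*\cdot a)$ and $\omega'(a^*\cdot a)$ for $a\in\cH$, since these also lie in $\cP$ and agree on $A$. By~\eqref{eq:triangular} and induction on length, the elements $x=\sum_iP_{E_i}a_i$ with $a_i\in\cH$ and disjoint $E_i\in\cE$ are dense in $\mathfrak A$. As $x^*x=\sum_ia_i^*P_{E_i}a_i$, we obtain $\omega\leq c_2\omega'$. By symmetry $\omega'\leq c_2\omega$.

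Put $\theta=1/c_2$. The functionals $\omega-\theta\omega'$ and $\omega'-\theta\omega$ lie in $\cP$ and agree on $A$. They have norm $(1-\theta)\|\omega\|$, and their difference is $(1+\theta)(\omega-\omega')$. Iteration gives $\|\omega-\omega'\|\leq2(1-\theta)^k\|\omega\|$ for all $k$.
\end{proof}

\subsection{Generating functions and derivations}

Let $\frac12\leq t<1$ and $\eps=1-t$. We record two identities. First, if $w\notin\alpha_s$ then $T_s^2=1+p_sT_s$ gives
\begin{equation}\label{eq:casimir}
(T_s\otimes1)\,\Xi=\Xi\,(1\otimes T_s),\qquad\text{where }\Xi=T_w\otimes T_w^*+T_{sw}\otimes T_{sw}^* .
\end{equation}
The sum of these tensors over $w\notin\alpha_s$, with weights $t^{\ell(w)+1}$, is
\begin{equation}\label{eq:weighted}
\sum_{w\in W}t^{\ell(w)}T_w\otimes T_w^*-\eps\sum_{w\notin\alpha_s}t^{\ell(w)}T_w\otimes T_w^* .
\end{equation}

Second, let $a^\flat$ be the transpose of $a$ in the basis $(\delta_w)$. This defines an anti-automorphism of $A$ fixing each $T_s$, each $\Phi_n$ and $G$. So it preserves $J$, and $\|a^\flat\|_Q=\|a\|_Q$. For a linear map $f$ from $\cH$ to a Hilbert space put
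$$
\Lambda_t(f)=\sum_{w\in W}t^{\ell(w)/2}\,\delta_w\otimes f(T_w),
$$
provided that this has finite norm. For each $a\in\cH$ there is a constant $c_a$ such that
\begin{equation}\label{eq:intertwine}
\bigl\|(a\otimes1)\Lambda_t(f)-\Lambda_t\bigl(f(a^\flat\,\cdot\,)\bigr)\bigr\|\leq c_a\,\eps\,\|\Lambda_t(f)\| .
\end{equation}
Indeed, for $a=T_s$ the coordinate of the difference at $w$ is $(t^{\ell(sw)/2}-t^{\ell(w)/2})f(T_{sw})$, and the general case follows by induction and linearity.

By a \textit{bimodule} we mean a Hilbert space $\cV$ with commuting unital $*$-representations of $Q$ and $Q^{\mathrm{op}}$. Write $[a,\eta]=a\eta-\eta a$. A \textit{derivation} is a linear map $\psi:\cH\to\cV$ with $\psi(ab)=\psi(a)b+a\psi(b)$. It is \textit{harmonic} if $\sum_{s\in S}\langle[T_s,\eta],\psi(T_s)\rangle=0$ for all $\eta\in\cV$.

\begin{prop}\label{prop:harmonic}
Every harmonic derivation is zero.
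\end{prop}
\begin{proof}
For $w\in W_n$ the vector $\psi(T_w)$ is a sum of $n$ terms $T_u\psi(T_s)T_v$ with $w=u\cdot s\cdot v$. By the Cauchy--Schwarz inequality and the bound $\|\Phi_k\|_Q\leq c_2$,
\begin{equation}\label{eq:growth}
\sum_{w\in W_n}\|\psi(T_w)\|^2\leq n\sum_{k=1}^n\ \sum_{u\in W_{k-1},\,s\in S,\,v\in W_{n-k}}\|T_u\psi(T_s)T_v\|^2\leq cn^2 .
\end{equation}

\emph{Step 1: a reduction.} Suppose that the norm of $\Phi_n$ decays exponentially in the left action. Then $Z=\sum_n\Phi_n\geq1$ converges in this action, and $b=\sum_n\sum_{w\in W_n}T_w\psi(T_w^*)$ converges by~\eqref{eq:growth}. Apply $x\otimes y\mapsto x\psi(y)$ to~\eqref{eq:casimir} and sum over $w\notin\alpha_s$. This gives $Z\psi(T_s)=[T_s,b]$, and harmonicity forces $\psi=0$. The same argument applies to the right action.

A central projection of either action commutes with both actions, so composing $\psi$ with it gives a harmonic derivation. Apply Lemma~\ref{lem:dichotomy} to both actions, identifying $Q^{\mathrm{op}}$ with $Q$ by $\flat$. It follows that we may assume $\Phi_n\geq1$ in both actions, for all $n$.

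\emph{Step 2: an identity.} Let $\kappa(x\otimes y)=\psi(x)y-x\psi(y)$. Then
\begin{equation}\label{eq:kappa}
\kappa(ax\otimes y)=a\kappa(x\otimes y)+\psi(a)xy,\qquad \kappa(x\otimes ya)=\kappa(x\otimes y)a-xy\psi(a).
\end{equation}
For $E\subseteq W$ define, summing sphere by sphere,
$$
Z_t(E)=\sum_{w\in E}t^{\ell(w)}T_wT_w^*\in Q,\qquad b_t(E)=\sum_{w\in E}t^{\ell(w)}\kappa(T_w\otimes T_w^*)\in\cV .
$$
We have $\|Z_t(E)\|\leq c_2/\eps$. By~\eqref{eq:growth} and Cauchy--Schwarz, the $n$th sphere contributes at most $cnt^n$ to $\|b_t(E)\|$, so $\|b_t(E)\|\leq c/\eps^2$. From \eqref{eq:casimir}, \eqref{eq:weighted} and \eqref{eq:kappa} we obtain
$$
\psi(T_s)Z+Z\psi(T_s)+[T_s,\,b_t(W)-\eps b_t(\alpha_s^c)]=0,\qquad\text{where } Z=Z_t(W)-\eps Z_t(\alpha_s^c).
$$
Multiplying by $\eps$ gives
\begin{equation}\label{eq:key}
\psi(T_s)\,\eps Z_t(W)+\eps Z_t(W)\,\psi(T_s)+[T_s,\eps b_t(W)]=[T_s,\eps^2b_t(\alpha_s^c)]+O(\eps).
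\end{equation}

Take limits along an ultrafilter with $t\to1$, and let $b(E)$ be the weak limit of $\eps^2b_t(E)$. Pair~\eqref{eq:key} with $\psi(T_s)$ and sum over $s$. Since $\psi$ is harmonic and $\eps Z_t(W)\geq1$ in both actions,
$$
2\sum_s\|\psi(T_s)\|^2\leq\sum_s\langle[T_s,b(\alpha_s^c)],\psi(T_s)\rangle .
$$
So it suffices to prove that $b(E)=0$ for all $E\in\cE$.

\emph{Step 3: $b(W)=0$.} Multiplying~\eqref{eq:key} by $\eps$ shows that $b(W)$ commutes with $\cH$. If $\eta\in\cV$ commutes with $\cH$ then
$$
\langle\psi(T_w)T_w^*,\eta\rangle=\langle\psi(T_w),T_w\eta\rangle=\langle T_{w^{-1}}\psi(T_{w^{-1}}^*),\eta\rangle .
$$
Spheres are invariant under inversion, so $\langle b_t(W),\eta\rangle=0$. Now take $\eta=b(W)$.

\emph{Step 4: $b(E)=0$.} Fix any $\eta\in\cV$. Define linear maps from $\cH$ to $\cV$ or its conjugate space by
$$
f_1(x)=\eps^{3/2}\psi(x),\quad f_2(x)=\eps^{1/2}\eta x,\quad f_3(x)=\eps^{1/2}\,\overline{x^*\eta},\quad f_4(x)=\eps^{3/2}\,\overline{\psi(x^*)} .
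$$
Then $\langle f_1(x),f_2(y)\rangle-\langle f_3(x),f_4(y)\rangle=\eps^2\langle\kappa(x\otimes y^*),\eta\rangle$. By \eqref{eq:sphere} and \eqref{eq:growth} the vectors $\xi_i=\Lambda_t(f_i)$ are bounded as $t\to1$. Each of their coordinates tends to $0$. For $x\in\mathfrak A$ put
$$
\omega(x)=\lim_t\bigl(\langle(x\otimes1)\xi_1,\xi_2\rangle-\langle(x\otimes1)\xi_3,\xi_4\rangle\bigr),
$$
so that $\omega(P_E)=\langle b(E),\eta\rangle$.

Let $a\in\cH$. For $i=2,3$, the map $f_i(a^\flat\cdot)$ is obtained from $f_i$ by replacing $\eta$ with a vector of norm at most $\|a\|_Q\|\eta\|$. Next, $f_1(a^\flat x)=a^\flat f_1(x)+\eps^{3/2}\psi(a^\flat)x$, and the last term contributes $O(\eps)$ to $\Lambda_t$. The case of $f_4$ is symmetric. So by~\eqref{eq:intertwine}
$$
\lim_t\|(a\otimes1)\xi_i\|\leq c\|a\|_Q\qquad(1\leq i\leq4),
$$
with $c$ independent of $a$. This extends to all $a\in A$ by continuity, so the limit is $0$ for $a\in J$. By polarisation, $\omega$ is a linear combination of elements of $\cP$.

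For $a\in\cH$, equations \eqref{eq:intertwine} and \eqref{eq:kappa} and Step~3 give
$$
\omega(a)=\lim_t\eps^2\bigl\langle a^\flat b_t(W)+\psi(a^\flat)Z_t(W),\eta\bigr\rangle=0 .
$$
By Proposition~\ref{prop:unique} we have $\omega=0$. Hence $b(E)=0$ for all $E\in\cE$.
\end{proof}

\begin{thm}\label{thm:finite}
The algebra $Q$ is finite dimensional.
\end{thm}
\begin{proof}
For a bimodule $\cV$ define $\partial:\cV\to\cV^S$ by $(\partial\eta)_s=[T_s,\eta]$. We claim that if $\partial$ is injective then it is bounded below. Otherwise choose $\eta_k$ in the spectral subspace of $\partial^*\partial$ for $[0,1/k]$, scaled so that $\|\partial\eta_k\|=1$. Then $\partial^*\partial\eta_k\to0$. By the Leibniz rule the sequence $\psi(a)=([a,\eta_k])_k$ is bounded for each $a\in\cH$. It defines a nonzero harmonic derivation into the Hilbert space ultrapower of $\cV$, contrary to Proposition~\ref{prop:harmonic}.

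Let $\pi$ be an irreducible representation of $Q$ and let $p$ be a rank one projection on its space. The operator $X_t(E)=\sum_{w\in E}t^{\ell(w)}\pi(T_w)p\,\pi(T_w)^*$ is of trace class, since the $\pi(\Phi_n)$ are bounded. By \eqref{eq:casimir} and \eqref{eq:weighted}, $X_t(W)-\eps X_t(\alpha_s^c)$ commutes with $\pi(T_s)$. As $0\leq X_t(\alpha_s^c)\leq X_t(W)$, we get $\|\partial X_t(W)\|\leq c\eps\|X_t(W)\|$ in the bimodule of Hilbert--Schmidt operators. By the claim, a nonzero Hilbert--Schmidt operator commutes with $\pi(Q)$. So $\pi$ is finite dimensional.

Suppose that $\pi$ is not an isolated point of the spectrum of $Q$. Let $\pi'$ be the direct sum of all other irreducible representations, each with infinite multiplicity. The state given by a unit vector $\xi$ of $\pi$ is then a limit of vector states given by unit vectors $\xi_k$ of $\pi'$. Choose $a_i\in Q$ such that the $\pi(a_i)\xi$ form an orthonormal basis, and define $X_k$ by $X_k\pi(a_i)\xi=\pi'(a_i)\xi_k$. In Hilbert--Schmidt norm, $\|X_k\|^2\to\dim\pi$ and $\|\partial X_k\|\to0$. By the claim there is a nonzero intertwiner from $\pi$ to $\pi'$, which is impossible.

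The spectrum of $Q$ is therefore discrete. It is compact because $Q$ is unital. So $Q$ has finitely many irreducible representations, all finite dimensional.
\end{proof}

\section{Stable rank and selflessness}\label{sec:main}

We now combine the results on $J$ and $Q$. We use the following known theorems.
\begin{enumerate}
\item[(a)] A separable, simple, stably finite $C^*$-algebra, unital or not, has stable rank one if its Cuntz semigroup is almost unperforated and almost divisible (Lin~\cite{Lin}).
\item[(b)] The stable rank of $A$ is at most the maximum of the stable ranks of $J$ and $A/J$ and the connected stable rank of $A/J$ (Rieffel~\cite[Theorem~4.11]{Rie}). Both ranks equal one for finite dimensional algebras.
\item[(c)] The universal $C^*$-algebra generated by $A$ and an isometry $L$ with $L^*aL=\tau(a)1$ is the reduced free product of $(A,\tau)$ and the Toeplitz algebra with its vacuum state (see \cite[Section~5]{Oz}). In this state $L+L^*$ has a semicircular distribution.
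\item[(d)] The reduced free product of two unital $C^*$-algebras with faithful tracial states is simple with a unique tracial state if one factor is abelian with atomless measure and the other is not $\mathbb C$ (Dykema~\cite[Theorem~2]{Dyk}).
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part 1 consists of Proposition~\ref{prop:simple} and Theorems \ref{thm:comparison} and~\ref{thm:finite}.

For part 2, note that $J$ is stably finite because $\tau$ is faithful. Every element of its Cuntz semigroup is the supremum of an increasing sequence of classes from the algebras $M_n(J)$, and $d_\tau$ preserves such suprema. So by Theorem~\ref{thm:comparison}, $x\leq y$ whenever $d_\tau(x)<d_\tau(y)$ or $d_\tau(y)=\infty$. It follows that $(k+1)x\leq ky$ implies $x\leq y$, which is almost unperforation.

Since $J$ is infinite dimensional, it contains arbitrarily many nonzero orthogonal positive elements. So $d_\tau$ takes arbitrarily small positive values, and by additivity its values are dense in $[0,\infty)$. Given $k\geq1$ and $x$ with $0<d_\tau(x)<\infty$, choose $y$ with $d_\tau(x)/(k+1)<d_\tau(y)<d_\tau(x)/k$. Then $ky\leq x\leq(k+1)y$. If $d_\tau(x)\in\{0,\infty\}$ the same holds with $y=x$. This is almost divisibility. By (a) the ideal $J$ has stable rank one, and by (b) and Theorem~\ref{thm:finite} so does $A$.

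For part 3, suppose first that $\varrho(q)>1$. We have $\Phi_n\geq\sum_{w\in W_n}\hat q_w$, and these numbers are unbounded. As $\|\Phi_n\|_Q\leq c_2$, this forces $Q=0$. So $1\in J$ is admissible, and Lemma~\ref{lem:circular} gives $L\in\mathbb B$ with $L+L^*\in A^\cU$ and $L^*aL=\tau(a)1$ for all $a\in A$. By (c) there is a $*$-homomorphism
$$
(A,\tau)*\bigl(C[-2,2],\text{semicircle law}\bigr)\longrightarrow A^\cU
$$
extending the diagonal embedding. By (d) it is injective and trace preserving. Hence $(A,\tau)$ is selfless.

Suppose now that $\varrho(q)\leq1$. Then $A$ has a character, as was observed in~\cite{CKL}. Indeed, define a character $\chi$ of $\cH$ by $\chi(T_s)=q_s^{1/2}$ if $q_s\leq1$ and $\chi(T_s)=-q_s^{-1/2}$ otherwise. Then $\chi(T_w)^2=\hat q_w$, so $\Lambda_t(\chi)\in\ell^2(W)$ for all $t<1$. Letting $t\to1$ in~\eqref{eq:intertwine} gives $|\chi(a)|\leq\|a\|$. Thus $A$ is not simple. Selfless algebras are simple \cite[Theorem~3.1]{Rob}, so $(A,\tau)$ is not selfless.
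\end{proof}

\appendix
\section{Strongly separated walls}\label{app}

Here we prove Theorem~\ref{thm:chain}. In the language of Caprace and Sageev~\cite{CS}, consecutive walls of the chain are \textit{strongly separated}. Their theory of cube complexes is applied to Coxeter groups by Caprace and Hume~\cite{CH}. We give a direct argument with roots.

Let $U=\mathbb R^S$ be the geometric representation of $W$, with invariant form $(\cdot,\cdot)$. Identify a root $\alpha$ with the half-space $\{x\mid x^{-1}\alpha<0\}$, so that $-\alpha=\alpha^c$. Two roots \textit{cross} if all four intersections $\pm\alpha\cap\pm\beta$ are nonempty. We use three standard facts.
\begin{itemize}
\item Roots which cross satisfy $|(\alpha,\beta)|<1$; see \cite[Section~2]{BH}.
\item A bounded subset of $U$ contains finitely many roots, since $W$ is discrete in $GL(U)$.
\item Every proper $W$-invariant subspace lies in the radical of the form. By the Perron--Frobenius theorem, the radical contains no nonzero vector with nonnegative coordinates, since $W$ is irreducible and not affine.
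\end{itemize}
A \textit{limit direction} of a set of roots is a limit of vectors $\beta/\|\beta\|$ with $\beta$ in the set and $\|\beta\|\to\infty$. Every infinite set of roots has a limit direction. The coordinates of a limit direction all have the same sign, so it does not lie in the radical.

\begin{lemma}\label{lem:span}
For every root $\alpha$, the roots $\beta\subseteq\alpha$ span $U$.
\end{lemma}
\begin{proof}
Let $\Psi$ be an infinite set of roots such that, for each $s\in S$, either $s\Psi=\Psi$ or $(\alpha_s,\cdot)$ is bounded on $\Psi$. Each $s$ then permutes or fixes the limit directions of $\Psi$, so these span $U$. In particular the limit directions of the set of all roots span $U$. Hence $(\alpha,\cdot)$ is unbounded on the roots, and infinitely many roots do not cross $\alpha$.

Let $U(\alpha)$ be the span of the roots $\beta\subseteq\alpha$. It contains $\alpha$, so $U(-\alpha)=r_\alpha U(\alpha)=U(\alpha)$. Choose $U_0$ of minimal dimension among these spaces, and let $\Psi=\{\alpha\mid U(\alpha)=U_0\}$. If $\beta$ does not cross some $\alpha\in\Psi$, then $\pm\beta\subseteq\pm\alpha$ for suitable signs, and so $\beta\in\Psi$ by minimality. Thus $\Psi$ is infinite, and every root outside $\Psi$ crosses every root in $\Psi$. If $\alpha_s\in\Psi$ then $sU_0=U_0$, so $s\Psi=\Psi$. By the first paragraph the limit directions of $\Psi$ span $U$. They lie in $U_0$, so $U_0=U$.
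\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chain}]
For $\alpha\supsetneq\beta$ let $\cF(\alpha,\beta)$ be the set of roots whose walls cut both $\alpha^c$ and $\beta$. By Lemma~\ref{lem:span} there is a basis of $U$ consisting of roots $\beta_1\supsetneq\dots\supsetneq\beta_n$. A root in $\cF(\beta_1,\beta_n)$ crosses every $\beta_i$. So a limit direction of this set would lie in the radical, and the set is finite.

Choose $\alpha\supsetneq\beta$ so that $\cF=\cF(\alpha,\beta)$ has minimal cardinality. Then $\cF(\alpha',\beta')=\cF$ whenever $\alpha'\supseteq\alpha$ and $\beta'\subseteq\beta$. Let $\beta'\subseteq\beta$. The equality $\cF=\cF(\alpha,r_{\beta'}\alpha^c)$ shows that $r_{\beta'}$ preserves $\cF$, and $\cF=\cF(r_\alpha\beta^c,\beta)$ shows that $r_\alpha$ does too.

The element $r_{\beta'}r_\alpha$ maps $\alpha$ properly into itself, so it has infinite order. Some positive power of it fixes $\cF$ pointwise. This power equals $r_{\beta'}r'$ for a reflection $r'\neq r_{\beta'}$. For $\gamma\in\cF$ we get $r_{\beta'}\gamma=r'\gamma$, and hence $(\gamma,\beta')=0$. By Lemma~\ref{lem:span} the root $\gamma$ lies in the radical, which is absurd. Thus $\cF=\emptyset$.

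Put $\sigma=r_\beta r_\alpha$, $D_{2k}=\sigma^k\alpha$ and $D_{2k+1}=\sigma^k\beta$. The reflection $r_\beta$ maps $D_0^c$ to $D_2$ and $D_1$ to $D_1^c$. So $D_k\supsetneq D_{k+1}$ for all $k$, and no wall cuts both $D_k^c$ and $D_{k+1}$.

Any two points are separated by finitely many walls, so the sets $D_k\setminus D_{k+1}$ cover $W$. They are the translates of $D_0\setminus D_1$ under $\langle r_\alpha,r_\beta\rangle$. As $W$ is not virtually cyclic, $D_0\setminus D_1$ is infinite, and hence it is cut by infinitely many walls. None of these walls cuts $D_{-1}^c$ or $D_2$, and only finitely many separate these two sets. Any other such wall has one side contained in $D_{-1}\setminus D_2$.
\end{proof}

\end{document}
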